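\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ad}{\operatorname{ad}}
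\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\Nm}{\operatorname{N}}

\begin{document}

\title{On the $p$-rationality of the cubic field of discriminant $-23$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R23, 11R16, 11R27, 11A07, 11F80}

\begin{abstract}
We prove that the cubic field of discriminant $-23$ and its Galois closure are $p$-rational for a positive proportion of primes $p$. That there are infinitely many such primes was known under the $abc$ conjecture for number fields. The proof expands the Mirimanoff polynomial around the exceptional units of the field, and shows that too many Wieferich primes would make an interpolation determinant violate the product formula. We deduce results on the periods of the Perrin sequence and on the deformations of the weight one newform of level $23$.
\end{abstract}

\maketitle

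\tableofcontents

\section*{Introduction}

A number field $F$ is called \textit{$p$-rational} if the Galois group of its maximal pro-$p$ extension unramified outside $p$ is a free pro-$p$ group. The notion was introduced by Movahhedi and Nguyen Quang Do \cite{MN} as a source of non-abelian fields satisfying Leopoldt's conjecture, and Greenberg \cite{greenberg} used it to construct Galois representations with open image. For a fixed field and large $p$, it is a version of Leopoldt's conjecture modulo $p$: it asks that a unit of $F$ which is a $p$-th power at every place above $p$ be a $p$-th power in $F$. One expects that this seldom fails.

\begin{conjecture}[Gras \cite{gras}]\label{conj:gras}
Every number field is $p$-rational for all but finitely many $p$.
\end{conjecture}

The conjecture is clear when $F$ has finitely many units. There are algorithms that test a given pair $(F,p)$ (see \cite{HJ}), and there are constructions of $p$-rational fields that depend on $p$ (see \cite{BM,LG}). For a fixed field with infinitely many units, it is already a problem to produce infinitely many $p$. The difficulty is of the same kind as that of finding infinitely many primes with $2^{p-1}\not\equiv1\pmod{p^2}$. Silverman \cite{silverman} obtained such primes from the $abc$ conjecture. Adapting his argument, Maire and Rougnant \cite{MR} showed, under the $abc$ conjecture for number fields, that a real quadratic field or an imaginary $S_3$-extension of $\QQ$ is $p$-rational for $\gg\log x$ primes $p\leq x$. The problem for the base $2$ was very recently settled unconditionally in \cite{bachmann}, by a determinant method due to Matsusaka, and a positive proportion of such primes is obtained in \cite{third}.

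In this article we treat the first non-abelian field. Let $\theta$ be a root of $x^3-x-1$. Let $K=\QQ(\theta)$ be the cubic field of discriminant $-23$, and let $H$ be its Galois closure, which is the Hilbert class field of $\QQ(\sqrt{-23})$.

\begin{theoremletter}[Theorem \ref{t:rational}]\label{thmA}
The set of primes $p$ for which both $K$ and $H$ are $p$-rational has lower natural density at least $1/500$.
\end{theoremletter}

For the field $H$, this removes the $abc$ conjecture from the theorem of Maire--Rougnant and replaces $\log x$ by the true order of magnitude $x/\log x$. We know of no earlier unconditional proof that a complex cubic field is $p$-rational for infinitely many $p$.

Our second result concerns the Perrin sequence $3,0,2,3,2,5,\ldots$, defined by $a_{m+3}=a_{m+1}+a_m$.

\begin{theoremletter}[Theorem \ref{t:perrin}]\label{thmB}
For a set of primes $p$ of lower natural density at least $1/500$, the period of the Perrin sequence modulo $p^2$ is $p$ times its period modulo $p$.
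\end{theoremletter}

This addresses a cubic analogue of the question of Wall \cite{wall} on the Fibonacci sequence.

Finally, let $\rho:\Gal(H/\QQ)\cong S_3\to\GL(2,\ZZ)$ be the Galois representation attached to the weight one newform $\eta(z)\eta(23z)$, and let $\overline\rho_p$ be its reduction modulo $p$.

\begin{theoremletter}[Theorem \ref{t:deformation}]\label{thmC}
For a set of primes $p$ of lower natural density at least $1/500$, the deformation problem for $\overline\rho_p$ with ramification allowed at $\{p,23,\infty\}$ is unobstructed, and its universal ring is $\ZZ_p[[T_1,T_2,T_3]]$.
\end{theoremletter}

For newforms of weight at least $3$, unobstructedness at all but finitely many primes is a theorem of Weston \cite{weston}. The relation between the question for Artin representations and Wieferich primes is discussed by B\"ockle--Guiraud--Kalyanswamy--Khare \cite{BGKK}.

All three theorems come from a lower bound for the number of degree one primes $\fp\mid p$ of $K$ with $\theta^{p-1}\not\equiv1\pmod{\fp^2}$. On the line $X_1+X_2+X_3=0$, consider Mirimanoff's form $(X_1^p+X_2^p+X_3^p)/p$. Its Taylor expansion modulo $\fp$ at a point of the line has a constant term made of Fermat quotients, and its next $p-1$ terms are those of a logarithm that does not depend on $p$. If $\theta^{p-1}\equiv1\pmod{\fp^2}$, the constant term vanishes at fifteen points. A form of degree $p$ then has about $15p$ prescribed Taylor coefficients, and this forces a high power of $\fp$ to divide a determinant built from the logarithms.

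The differential equation of the truncated logarithm was used to count its zeros modulo a single prime by Heath-Brown \cite{HB}. The idea of accumulating the Wieferich conditions at many primes in one determinant appears in \cite{bachmann,third}, though we use no result of those papers. Our zero estimate is the classical Wronskian argument of Siegel and Shidlovsky, and the archimedean estimate is in the style of Bost's slope method \cite{bost}. The new difficulty over $K$ is that the congruence is available only at primes of degree one, while denominators occur at all primes and there are three archimedean embeddings to pay for. We make up for this using the exceptional units of $K$, a cancellation in the first denominator of the logarithm, and the collisions among the exceptional units at a prime above $5$.

\begin{remark}
Theorem \ref{thmA} falls well short of Conjecture \ref{conj:gras}, even for $K$. The proof ends with the comparison of two explicit constants, $162.42$ and $159.87$. It depends on the small height of $\theta$, and we claim nothing for other cubic fields. We have not optimized the constant $1/500$.
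\end{remark}

Here is the plan of the article. Section \ref{sect:rational} reduces $p$-rationality to a statement about Fermat quotients. Section \ref{sect:points} introduces the fifteen points and computes the local expansions. In Section \ref{sect:det}, we construct the determinant and estimate it at every place. Theorems \ref{thmA} to \ref{thmC} are proved in Section \ref{sect:count}. The appendix contains the numerical values that we need, all of which can be checked by hand.

\section*{Notation}

The letter $p$ denotes an odd prime. For a number field $F$, we write $\OO_F$ for its ring of integers, $h_F$ for its class number and $r_2(F)$ for its number of complex places. If $S$ is a finite set of rational primes, $G_{F,S}$ is the Galois group of the maximal extension of $F$ unramified outside $S$ and $\infty$. For a prime $\fp$ of $K$, we write $\ord_\fp$ for the normalized valuation and $\Nm\fp$ for the norm. A \textit{degree one prime} is a prime $\fp\mid p$ of $K$ with $K_\fp=\QQ_p$. It is called \textit{Wieferich} if $\theta^{p-1}\equiv1\pmod{\fp^2}$. We put $x_+=\max(x,0)$, and $[t^k]f$ is the coefficient of $t^k$ in a power series $f$. All implied constants are absolute.

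\section{$p$-rational fields and Fermat quotients}\label{sect:rational}

We recall the standard criterion for $p$-rationality, and then specialize it to $K$ and $H$. A general reference for the Galois cohomology is \cite{NSW}.

\subsection{A criterion in terms of units}

\begin{lemma}\label{l:criterion}
Let $F$ be a number field, and let $p\nmid h_F$ be an odd prime unramified in $F$. Suppose that the map
\[\iota_F:\OO_F^\times\otimes\FF_p\to\bigoplus_{\mathfrak P\mid p}\OO_{F_{\mathfrak P}}^\times\otimes\FF_p\]
is injective. Then $\dim H^1(G_{F,\{p\}},\FF_p)=r_2(F)+1$, and $F$ is $p$-rational.
\end{lemma}
\begin{proof}
No completion of $F$ above $p$ contains a primitive $p$-th root of unity. So the target of $\iota_F$ has dimension $[F:\QQ]$, and by Dirichlet's unit theorem the cokernel has dimension $r_2(F)+1$. Since $p\nmid h_F$, class field theory identifies the dual of this cokernel with $H^1(G_{F,\{p\}},\FF_p)$.

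For any finite set $S$ containing $p$, Tate's global Euler characteristic formula reads
\begin{equation}\label{eq:euler}
\dim H^2(G_{F,S},\FF_p)=\dim H^1(G_{F,S},\FF_p)-r_2(F)-1.
\end{equation}
Hence $H^2(G_{F,\{p\}},\FF_p)=0$. The second cohomology of the maximal pro-$p$ quotient of $G_{F,\{p\}}$ injects into this group, so that quotient is free.
\end{proof}

\subsection{The cubic field and its Galois closure}

Let $\mathcal P$ be the set of rational primes lying below at least one degree one prime of $K$ that is not Wieferich.

\begin{lemma}\label{l:reduction}
If $p\in\mathcal P$ and $p\nmid 6\cdot23\,h_Kh_H$, then $\iota_K$ and $\iota_H$ are injective.
\end{lemma}
\begin{proof}
Let $\fp\mid p$ be a degree one prime that is not Wieferich. Every $p$-th power $u\in\ZZ_p^\times$ satisfies $u^{p-1}\equiv1\pmod{p^2}$, so the unit $\theta$ is not a $p$-th power in $K_\fp$. It does not become one in a completion of $H$ above $\fp$, since the local degree is at most $2$. Thus $\iota_K$ and $\iota_H$ are non-zero.

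The source of $\iota_K$ has dimension one. The map $\iota_H$ is equivariant for $\Gal(H/\QQ)\cong S_3$. The representation $\OO_H^\times\otimes\QQ$ is the permutation representation on the three infinite places of $H$ minus the trivial one, i.e.\ it is the two-dimensional irreducible representation. As $p\geq5$, the source of $\iota_H$ is irreducible too. The lemma follows.
\end{proof}

\section{Exceptional units and the Mirimanoff form}\label{sect:points}

\subsection{Fifteen points on a line}

For a ring $R$, let
\[V(R)=\{(x_1,x_2,x_3)\in R^3:x_1+x_2+x_3=0\}.\]
We denote the coordinate functions by $X_1,X_2,X_3$. A \textit{form} is a homogeneous polynomial in $X_1$ and $X_2$, and $X_3$ stands for $-X_1-X_2$.

The unit $\theta$ satisfies $\theta^3=\theta+1$, and therefore also $\theta^5=\theta^4+1$. These two relations account for the twelve exceptional units of $K$, which go back to Nagell. Define subsets of $V(\OO_K)$ by
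\begin{align*}
\Sigma_0&=\{(0,1,-1),\ (-1,0,1),\ (1,-1,0)\},\\
\Sigma_A&=\{\text{the six permutations of }(\theta^3,-\theta,-1)\},\\
\Sigma_B&=\{\text{the six permutations of }(\theta^5,-\theta^4,-1)\},
\end{align*}
and let $\Sigma$ be their union. Comparing the absolute values of the coordinates under the real embedding shows that $\Sigma$ defines fifteen distinct points of the projective line $\PP(V)$.

Each non-zero coordinate of a vector $v\in\Sigma$ is $\pm$ a power of $\theta$. In particular, we may fix $v'\in V(\OO_K)$ with
\[v_1v_2'-v_2v_1'=1.\]
We use $v+tv'$ as a parametrization near $v$. To $v$ we attach three power series in $K[[t]]$:
\[f_{1,v}=v_1,\qquad f_{2,v}=v_2,\qquad f_{3,v}=\sum_{i:\,v_i\neq0}v_i\log\left(1+\frac{v_i'}{v_i}t\right).\]

\begin{lemma}\label{l:denominators}
Let $v\in\Sigma$.
\begin{enumerate}
\item For all $k\geq1$, we have $k\cdot[t^k]f_{3,v}\in\OO_K$.
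\item If $v\notin\Sigma_0$ and $\fp\mid p$ is a degree one prime, then $[t^k]f_{3,v}$ is $\fp$-integral for all $k<2p$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $k\cdot[t^k]f_{3,v}=(-1)^{k-1}\sum_{v_i\neq 0}(v_i')^kv_i^{1-k}$, which gives (1). In (2), only $k=p$ needs attention. All three $v_i$ are units, so $v_i^{1-p}\equiv1\pmod\fp$. The sum is then congruent to $(v_1'+v_2'+v_3')^p=0$ modulo $\fp$, and $\ord_\fp(p)=1$.
\end{proof}

\subsection{Expansions at a Wieferich prime}

Consider the three forms of degree $p$ with integer coefficients
\[G_1=X_1^p,\qquad G_2=X_2^p,\qquad G_3=\frac{X_1^p+X_2^p+X_3^p}{p}.\]

\begin{proposition}\label{p:congruence}
Let $\fp\mid p$ be a Wieferich degree one prime. Then for all $v\in\Sigma$, all $i\in\{1,2,3\}$ and all $k<p$,
\[[t^k]\,G_i(v+tv')\equiv[t^k]\,f_{i,v}\pmod{\fp}.\]
\end{proposition}
\begin{proof}
For $i=1,2$ we have $(v_i+tv_i')^p\equiv v_i^p\equiv v_i$ modulo $(\fp,t^p)$.

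For $i=3$, recall that $\binom pk\equiv(-1)^{k-1}p/k\pmod{p^2}$ when $0<k<p$. Suppose $v_j\neq0$. Then $v_j=\pm\theta^m$, so the hypothesis gives $v_j^p\equiv v_j\pmod{\fp^2}$. Hence
\[(v_j+tv_j')^p=v_j^p\left(1+\frac{v_j'}{v_j}t\right)^p\equiv v_j+p\,v_j\sum_{0<k<p}\frac{(-1)^{k-1}}{k}\left(\frac{v_j'}{v_j}t\right)^k\pmod{(\fp^2,t^p)}.\]
If $v_j=0$, then $(v_j+tv_j')^p$ is divisible by $t^p$. Now sum over $j$, use $v_1+v_2+v_3=0$, and divide by $p$.
\end{proof}

\section{An interpolation determinant}\label{sect:det}

Throughout this section $n$ is a large integer. We put
\[d=11n-25,\qquad u_v=\begin{cases}3n&\text{if }v\in\Sigma_0,\\2n&\text{if }v\in\Sigma_A\cup\Sigma_B,\end{cases}\]
so that $\sum_vu_v=33n=3d+75$. Let $\mathcal M$ be the following matrix over $K$. Its $3d$ rows are indexed by the pairs $(i,P)$, where $i\in\{1,2,3\}$ and $P$ is a monomial of degree $d-1$ in $X_1,X_2$. Its $33n$ columns are indexed by the pairs $(v,k)$, where $v\in\Sigma$ and $0\leq k<u_v$. The entry in row $(i,P)$ and column $(v,k)$ is
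\[[t^k]\big(P(v+tv')\,f_{i,v}(t)\big).\]

\subsection{The zero estimate}

\begin{proposition}\label{p:rank}
The matrix $\mathcal M$ has rank $3d$.
\end{proposition}
\begin{proof}
Embed $K$ in $\CC$. A linear relation among the rows is a non-zero triple $(P_1,P_2,P_3)$ of forms of degree $d-1$ such that $\sum_iP_i(v+tv')f_{i,v}(t)$ vanishes to order at least $u_v$ for every $v$. Suppose that one exists.

Choose a linear form $T$ that vanishes at no point of $\Sigma$, and an affine coordinate $x$ on $\PP(V)$ with its pole at $T=0$. Let $x_v$ be the coordinate of $v$. The functions $q_i=P_i/T^{d-1}$ are polynomials in $x$ of degree less than $d$. For $i=1,2$ let $\lambda_i=\log(X_i/X_3)$. This is a multivalued function whose derivative is rational, vanishes at $x=\infty$, and has at most simple poles, all at points of $\Sigma_0$. Put
\[F_1=q_1+q_3\lambda_1,\qquad F_2=q_2+q_3\lambda_2,\qquad F_3=q_3.\]
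Since $v_3=-v_1-v_2$, we have $f_{3,v}=v_1\lambda_1+v_2\lambda_2+c_v$ on a small sector at $x_v$, for a constant $c_v$ depending on the branches. So the function
\[A_v=v_1F_1+v_2F_2+c_vF_3\]
extends holomorphically to $x_v$ and vanishes there to order at least $u_v$. Note that $(v_1,v_2)\neq(0,0)$.

Suppose first that $q_3\neq0$. No non-trivial linear combination of $\lambda_1$ and $\lambda_2$ is rational, so $F_1,F_2,F_3$ are linearly independent over $\CC$. Their Wronskian $W$, whose $i$-th column is $(F_i,F_i',F_i'')$, is therefore non-zero. For $i=1,2$, subtract $\lambda_i$ times the third column from the $i$-th. The entries of the first two columns become rational functions that are $O(x^{d-1})$ at infinity, and whose finite poles lie in $\Sigma_0$ and have order at most $2$. Hence
\[W\cdot\prod_{v\in\Sigma_0}(x-x_v)^4\]
is a non-zero polynomial of degree at most $3d+12$.

On the other hand, replacing a suitable one of $F_1,F_2$ by $A_v$ multiplies $W$ by a non-zero constant. The column of $A_v$ vanishes to order at least $u_v-2$ at $x_v$. The column of the other $F_i$, modified as above, has a pole of order at most $2$. So $W$ vanishes to order at least $u_v-4$ at $x_v$. Summing over $v$ gives $33n-60\leq3d+12=33n-63$, which is false.

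Suppose next that $q_3=0$. If $q_1$ and $q_2$ are linearly independent, then $q_1q_2'-q_1'q_2$ is a non-zero polynomial of degree less than $22n$ with at least $33n-15$ zeros, which is impossible. Otherwise $q_i=\gamma_iq$ for some $q\neq0$ and $(\gamma_1,\gamma_2)\neq(0,0)$, and $A_v=(\gamma_1v_1+\gamma_2v_2)q$. The constant factor vanishes for at most one $v$. So $q$ has at least $30n>d$ zeros, which is again impossible.
\end{proof}

Order the columns of $\mathcal M$ so that $(v,k)$ precedes $(v,k+1)$, and discard each column that is a linear combination of earlier ones. By Proposition \ref{p:rank}, exactly $75$ columns are discarded. Let
\[\Delta\in K^\times\]
be the determinant of the remaining square matrix. By construction,
\begin{equation}\label{eq:greedy}
\text{$\Delta$ is unchanged if we add to each column of $\mathcal M$ a combination of earlier columns.}
\end{equation}

\subsection{Estimates at the finite places}

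Define three continuous, compactly supported functions on $[0,\infty)$ by
\begin{align*}
e_1(x)&=\min\big(11,\ 3(3-x)_++12(2-x)_+\big),\\
e_2(x)&=\min\big(11,\ 3(3-x)_++12(2-2x)_+\big),\\
g(x)&=\big(3\min(3,x)+12\min(2,x)-11-x\big)_+.
\end{align*}

\begin{lemma}\label{l:large}
Let $p>\max(23,\sqrt{3n})$ and let $\fp\mid p$.
\begin{enumerate}
\item We have $\ord_\fp\Delta\geq-n\,e_1(p/n)$.
\item If $\fp$ has degree one, then $\ord_\fp\Delta\geq-n\,e_2(p/n)$.
\item If $\fp$ has degree one and is Wieferich, then $\ord_\fp\Delta\geq n\,g(p/n)-n\,e_2(p/n)-75$.
\end{enumerate}
\end{lemma}
\begin{proof}
The prime $p$ is unramified in $K$ and $p^2>3n$. By Lemma \ref{l:denominators} (1), every entry of $\mathcal M$ has valuation at least $-1$. The non-integral entries lie in the $d$ rows with $i=3$ and in the columns with $k\geq p$. The number of such columns is $3(3n-p)_++12(2n-p)_+$. Each term in the expansion of $\Delta$ uses every row and column at most once, and (1) follows.

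If $\fp$ has degree one, then by Lemma \ref{l:denominators} (2) the columns with $v\notin\Sigma_0$ and $k<2p$ are integral as well. This gives (2).

For (3), consider the columns with $k<p$, all of which are integral. By Proposition \ref{p:congruence}, the entry of such a column in row $(i,P)$ is congruent modulo $\fp$ to $[t^k](PG_i)(v+tv')$. The forms $PG_i$ have degree $d-1+p$, so they lie in a space of dimension $d+p$. These columns therefore have rank at most $d+p\leq 11n+p$ modulo $\fp$. At least $3\min(3n,p)+12\min(2n,p)-75$ of them occur in $\Delta$. After an invertible $\ZZ_p$-linear transformation of those that occur, at least $n\,g(p/n)-75$ of them are divisible by $p$. Divide these by $p$. They remain integral and the other columns have not changed, so the argument for (2) applies to the resulting determinant.
\end{proof}

The ideal $\fq=(5,\theta-2)$ is a degree one prime. Modulo $\fq$, the twelve points of $\Sigma_A\cup\Sigma_B$ collapse to three, and this gives a further gain.

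\begin{lemma}\label{l:five}
We have $\ord_\fq\Delta\geq8n^2-O(n\log n)$.
\end{lemma}
\begin{proof}
We identify $K_\fq$ with $\QQ_5$. Modulo $\fq$, we have $(\theta^3,-\theta,-1)\equiv(3,3,4)$ and $(\theta^5,-\theta^4,-1)\equiv(2,4,4)$. So for each $v\in\Sigma_A\cup\Sigma_B$, one of the three linear forms
\[\ell\in\{X_1-X_2,\ X_2-X_3,\ X_3-X_1\}\]
has the property that $\ell(v+tv')$ lies in the ideal $(5,t)$ of $\ZZ_5[t]$.

Let $m=\lfloor8n/3\rfloor$. Let $\Lambda$ be the lattice of forms of degree $d-1$ over $\ZZ_5$ that lie in $(5,\ell)^m$ for each of the three $\ell$. Complete $\ell$ to a basis $\ell,\ell'$ of the linear forms. The condition for $\ell$ says that the coefficient of $\ell^j\ell'^{\,d-1-j}$ is divisible by $5^{m-j}$ for all $j<m$. So $\Lambda$ has index at most $5^{3m(m+1)/2}$ in the lattice of all forms of degree $d-1$.

Replace the monomials by a basis of $\Lambda$ in each of the three blocks of rows. This raises the valuation of the determinant by at most $9m(m+1)/2$. For $P\in\Lambda$ and $v\notin\Sigma_0$, we have $P(v+tv')\in(5,t)^m$. By Lemma \ref{l:denominators} (1), the new entries in column $(v,k)$ have valuation at least $m-k-O(\log n)$ if $v\notin\Sigma_0$, and at least $-O(\log n)$ if $v\in\Sigma_0$. The discarded columns affect the sum of these bounds by $O(n)$. Therefore
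\[\ord_\fq\Delta\geq12\sum_{0\leq k<2n}(m-k)-\frac92m^2-O(n\log n)=(64-24-32)n^2-O(n\log n).\qedhere\]
\end{proof}

\begin{corollary}\label{c:lower}
As $n\to\infty$,
\[\log|\Nm_{K/\QQ}\Delta|\geq C_{\mathrm{fin}}\,n^2-57\,n\sum_{\substack{p\in\mathcal P\\p\leq22n}}\log p-o(n^2),\]
where $C_{\mathrm{fin}}=\int_0^\infty(g-2e_1-e_2)\,dx+8\log5$.
\end{corollary}
\begin{proof}
We have $\log|\Nm_{K/\QQ}\Delta|=\sum_\fp\ord_\fp(\Delta)\log\Nm\fp$. The number $\lcm(1,\ldots,3n)^d\Delta$ is an algebraic integer. So the primes $\fp\neq\fq$ above rational primes $p\leq\sqrt{3n}$ contribute at least $-O(n^{3/2}\log n)$, and those above $p>22n$ contribute at least $0$. Lemma \ref{l:five} bounds the contribution of $\fq$.

For the remaining primes we use Lemma \ref{l:large} and the identity $\sum_{\fp\mid p}\log\Nm\fp=3\log p$. Their contribution is at least
\[-3n\sum_pe_1(p/n)\log p+n\sum_{\deg\fp=1}(e_1-e_2+g)(p/n)\log p-n\sum_{\substack{\deg\fp=1\\\fp\text{ not Wieferich}}}g(p/n)\log p-O(n),\]
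all sums being over $\sqrt{3n}<p\leq22n$. By the prime number theorem, the first sum is $n\int e_1+o(n)$. By the prime ideal theorem for $K$, we have $\sum_{\deg\fp=1,\,p\leq x}\log p\sim x$, so the second sum is $n\int(e_1-e_2+g)+o(n)$. In the third sum, each $p$ belongs to $\mathcal P$ and occurs at most three times, and $g\leq g(3)=19$.
\end{proof}

\subsection{Estimates at the infinite places}

Equip $V(\CC)$ with the Hermitian norm
\[\|x\|^2=\frac{|x_1|^2+|x_2|^2+|x_3|^2}{\sqrt3}.\]
The basis $(1,0,-1),(0,1,-1)$, which is dual to $X_1,X_2$, has Gram determinant $1$. Consequently $|x_1y_2-x_2y_1|=\|x\|\,\|y\|$ whenever $x$ and $y$ are orthogonal. Each linear form $X_i$ has squared norm $2/\sqrt3$.

Fix an embedding $\sigma:K\to\CC$, and use it to regard $\Sigma$ as a subset of $V(\CC)$. For $v\in\Sigma$, put
\[s(\sigma,v)=\min_{i:\,v_i\neq0}\frac{3|v_i|^2}{2(|v_1|^2+|v_2|^2+|v_3|^2)}.\]
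This measures the distance from $v$ to the singularities of $f_{3,v}$.

\begin{lemma}\label{l:cauchy}
For each $v$, fix $s_v<s(\sigma,v)$ independently of $n$. For each column $(v,k)$ choose $s_{v,k}\in[0,s_v]$, with $s_{v,k}\geq1/(11n)$ if $k>0$. Then, with the convention $0\log0=0$,
\[\log|\sigma\Delta|\leq-\frac34d^2+\sum_{(v,k)}\left((d-2k)\log\|v\|-\frac k2\log s_{v,k}-\frac{d-k}2\log(1-s_{v,k})\right)+o(n^2),\]
where the sum runs over all columns of $\mathcal M$.
\end{lemma}
\begin{proof}
We first change the rows. Let $W_1,W_2$ be orthonormal coordinates on $V(\CC)$. The passage from $X_1,X_2$ to $W_1,W_2$ has determinant of absolute value $1$, and so does the induced map on forms of degree $d-1$. The forms
\[Q_j=\binom{d-1}j^{1/2}W_1^jW_2^{d-1-j}\qquad(0\leq j<d)\]
satisfy $\sum_j|Q_j(x)|^2=\|x\|^{2(d-1)}$. Let $\Delta'$ be the determinant obtained by using the $Q_j$ in place of the monomials. By Stirling's formula,
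\[\log|\sigma\Delta|=\log|\Delta'|-\frac32\sum_j\log\binom{d-1}j=\log|\Delta'|-\frac34d^2+O(n\log n).\]

Next we change the columns. The function $\sum_{v_i\neq0}v_i\log(x_i/v_i)$, defined for $x$ near $v$, is homogeneous of degree $0$ because $\sum v_i=0$. So the entries of a given row at $v$ are the Taylor coefficients of $\Phi(v+tv')$, for a germ $\Phi$ that is homogeneous of degree $d-1$. Let $v''=v'+\beta v$ be orthogonal to $v$, so that $\|v''\|=\|v\|^{-1}$. We have
\[\Phi(v+tv'')=(1+\beta t)^{d-1}\,\Phi\left(v+\frac t{1+\beta t}v'\right).\]
Thus replacing $v'$ by $v''$ adds to each column a combination of earlier columns. By \eqref{eq:greedy}, this does not change $\Delta'$.

Let $0<s\leq s_v$, and consider the circle $|t|=\|v\|^2\sqrt{s/(1-s)}$. On it we have $\|v+tv''\|^2=\|v\|^2/(1-s)$. Computing the norm of $X_i$ in the orthogonal basis $v,v''$ gives
\[\frac{|v_i|^2}{\|v\|^2}+|v_i''|^2\|v\|^2=\frac2{\sqrt3}.\]
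It follows that a zero of $v_i+tv_i''$ can only lie on the circle with parameter $s=\frac{\sqrt3}2|v_i|^2/\|v\|^2$. When $v_i\neq0$, this value is at least $s(\sigma,v)$. Hence the logarithms are holomorphic on the closed disc with parameter $s_v$, and are bounded there independently of $n$. By Cauchy's inequality, every entry in column $(v,k)$ is
\[\ll\|v\|^{d-1-2k}\,s^{-k/2}(1-s)^{-(d-1-k)/2},\]
with a constant that depends only on the $s_v$. For $k=0$ this also holds with $s=0$.

Take $s=s_{v,k}$, and bound $|\Delta'|$ by $(3d)!$ times the product of these bounds. The logarithm of each bound is $O(n\log n)$ in absolute value, so including the $75$ discarded columns changes the total by $o(n^2)$.
\end{proof}

For $0<u<11$, put
\[I(u)=\frac12\int_0^u\left(y\log\frac{11}y+(11-y)\log\frac{11}{11-y}\right)dy,\]
and put
\[I'=\frac12\int_0^2\left(y\log19+(11-y)\log\frac{19}{18}\right)dy.\]
Finally, let $\Pi$ be the product of the six numbers $|\sigma v_1|^2+|\sigma v_2|^2+|\sigma v_3|^2$, where $\sigma$ runs over the three embeddings of $K$ and $v$ over the two vectors $(\theta^3,-\theta,-1)$ and $(\theta^5,-\theta^4,-1)$.

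\begin{corollary}\label{c:upper}
As $n\to\infty$, we have $\log|\Nm_{K/\QQ}\Delta|\leq C_\infty n^2+o(n^2)$, where
\[C_\infty=-\frac{1089}4+54\log\frac43+54\log\frac\Pi{27}+9I(3)+30I(2)+6I'.\]
\end{corollary}
\begin{proof}
We apply Lemma \ref{l:cauchy} to the three embeddings. If $\sigma$ is real and $v\in\Sigma_B$, take $s_{v,k}=1/19$ for all $k$. In all other cases take $s_{v,k}=k/(11n)$. Lemma \ref{l:table} in the appendix shows that these choices are allowed.

The three terms $-\frac34d^2$ contribute $-\frac{1089}4n^2+O(n)$.

The sum $\sum_{k<u_v}(d-2k)$ equals $24n^2+O(n)$ for $v\in\Sigma_0$ and $18n^2+O(n)$ otherwise. The nine pairs $(\sigma,v)$ with $v\in\Sigma_0$ have $\|v\|^4=4/3$, so their norms contribute $54\log(4/3)$ to the coefficient of $n^2$. The norm is invariant under permutations of the coordinates, so the other norms contribute $6\cdot18\cdot\frac12\log(\Pi/27)$.

The remaining terms are Riemann sums. They contribute $I(3)$ for each of the nine pairs with $v\in\Sigma_0$, $I'$ for each of the six pairs with $\sigma$ real and $v\in\Sigma_B$, and $I(2)$ for each of the other thirty pairs.
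\end{proof}

\section{Counting the primes}\label{sect:count}

We now compare the two estimates for the norm of $\Delta$.

\begin{proposition}\label{p:density}
The set $\mathcal P$ has lower natural density at least $1/500$.
\end{proposition}
\begin{proof}
By Proposition \ref{p:constants} in the appendix, $C_{\mathrm{fin}}-C_\infty>2.55$. Corollaries \ref{c:lower} and \ref{c:upper} then give
\[\sum_{\substack{p\in\mathcal P\\p\leq22n}}\log p\geq\frac{2.55}{57}\,n\]
for all large $n$. Taking $n=\lfloor x/22\rfloor$, we find that $\mathcal P$ contains at least $\left(\frac{2.55}{1254}-o(1)\right)x/\log x$ primes up to $x$. As $500\cdot2.55=1275>1254$, the proposition follows.
\end{proof}

Each of the three theorems below will be proved for all but finitely many $p\in\mathcal P$.

\subsection{$p$-rationality}

\begin{theorem}\label{t:rational}
The set of primes $p$ for which both $K$ and $H$ are $p$-rational has lower natural density at least $1/500$.
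\end{theorem}
\begin{proof}
By Lemmas \ref{l:criterion} and \ref{l:reduction}, this set contains every $p\in\mathcal P$ that does not divide $6\cdot23\,h_Kh_H$. Now apply Proposition \ref{p:density}.
\end{proof}

\subsection{The Perrin sequence}

\begin{theorem}\label{t:perrin}
For a set of primes $p$ of lower natural density at least $1/500$, the period of the Perrin sequence modulo $p^2$ is $p$ times its period modulo $p$.
\end{theorem}
\begin{proof}
The $m$-th term of the sequence is the trace of $\theta^m$. Let $p\in\mathcal P$ with $p\neq23$. The trace form on $\OO_K=\ZZ[\theta]$ is perfect modulo $p^j$, so the period modulo $p^j$ is the order of $\theta$ in $(\OO_K/p^j)^\times$. For $j=1$ this order is prime to $p$. The kernel of $(\OO_K/p^2)^\times\to(\OO_K/p)^\times$ has exponent $p$, so the ratio of the two orders is $1$ or $p$. If $\fp\mid p$ is a degree one prime that is not Wieferich, the order of $\theta$ modulo $\fp^2$ is divisible by $p$. Hence the ratio is $p$.
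\end{proof}

\subsection{Deformations of the weight one form of level $23$}

\begin{theorem}\label{t:deformation}
For a set of primes $p$ of lower natural density at least $1/500$, we have
\[H^2(G_{\QQ,\{p,23\}},\ad\overline\rho_p)=0,\]
and the universal deformation ring of $\overline\rho_p$, as a representation of $G_{\QQ,\{p,23\}}$, is $\ZZ_p[[T_1,T_2,T_3]]$.
\end{theorem}
\begin{proof}
Let $p\in\mathcal P$ be prime to $6\cdot23\,(23^6-1)h_Kh_H$, and let $S=\{p,23\}$. No prime of $H$ above $23$ has norm congruent to $1$ modulo $p$, so every homomorphism $G_{H,S}\to\FF_p$ is unramified above $23$. By Lemmas \ref{l:criterion} and \ref{l:reduction}, $H^1(G_{H,S},\FF_p)$ has dimension $r_2(H)+1$. Then \eqref{eq:euler} gives $H^2(G_{H,S},\FF_p)=0$.

The subgroup $G_{H,S}$ of $G_{\QQ,S}$ has index $6$, which is prime to $p$, and it acts trivially on $\ad\overline\rho_p$. Restriction to it is injective on cohomology, so $H^2(G_{\QQ,S},\ad\overline\rho_p)=0$. The representation $\overline\rho_p$ is two-dimensional, odd and absolutely irreducible. By \cite{mazur}, the universal deformation ring of such a representation is a power series ring in three variables over $\ZZ_p$ as soon as this $H^2$ vanishes.
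\end{proof}

\section{Appendix: The numerical constants}\label{sect:numerics}

Here $\theta=1.32471795\ldots$ denotes the real root of $x^3-x-1$. The two complex roots have squared absolute value $\theta^{-1}$.

\begin{lemma}\label{l:table}
For $v\in\Sigma_0$, we have $s(\sigma,v)=3/4>3/11$. If $\sigma$ is real and $v\in\Sigma_B$, then $s(\sigma,v)>1/19$. In all other cases $s(\sigma,v)>2/11$. Moreover, $\Pi<2604.27$.
\end{lemma}
\begin{proof}
The first assertion is immediate. The other cases are listed below.
\[\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c}
\sigma&v&\sum_i|\sigma v_i|^2&\min_i|\sigma v_i|^2&s(\sigma,v)\\\hline
\text{real}&\Sigma_A&\theta^6+\theta^2+1=8.159191\ldots&1&0.1838\ldots\\
\text{real}&\Sigma_B&\theta^{10}+\theta^8+1=27.127009\ldots&1&0.0552\ldots\\
\text{complex}&\Sigma_A&\theta^{-3}+\theta^{-1}+1=2.185037\ldots&\theta^{-3}=0.430159\ldots&0.295\ldots\\
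\text{complex}&\Sigma_B&\theta^{-5}+\theta^{-4}+1=1.569840\ldots&\theta^{-5}=0.245122\ldots&0.234\ldots
\end{array}\]
We have $2/11=0.1818\ldots$ and $1/19=0.0526\ldots$, and
\[\Pi<8.1592\cdot27.1271\cdot(2.18504\cdot1.56985)^2<2604.27.\qedhere\]
\end{proof}

\begin{proposition}\label{p:constants}
We have $C_{\mathrm{fin}}>162.42$ and $C_\infty<159.87$.
\end{proposition}
\begin{proof}
The functions $g$, $e_1$ and $e_2$ are piecewise linear. On their supports, their graphs join the following vertices:
\begin{align*}
g&:\ (\tfrac{11}{14},0),\ (2,17),\ (3,19),\ (22,0),\\
e_1&:\ (0,11),\ (\tfrac{22}{15},11),\ (2,3),\ (3,0),\\
e_2&:\ (0,11),\ (\tfrac{22}{27},11),\ (1,6),\ (3,0).
\end{align*}
Their integrals are $5847/28$, $641/30$ and $893/54$ respectively. Hence
\[C_{\mathrm{fin}}=\frac{5847}{28}-\frac{641}{15}-\frac{893}{54}+8\log5>208.8214-42.7334-16.5371+12.8755>162.42.\]

For the second constant, integration gives
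\[I(u)=\frac{11u}4+\frac{u^2}4\log\frac{11}u-\frac{(11-u)^2}4\log\frac{11}{11-u},\qquad I'=\log19+10\log\frac{19}{18}.\]
Thus $I(3)<6.0782$, $I(2)<3.1412$ and $I'<3.4852$. We also have $54\log(4/3)<15.535$ and, by Lemma \ref{l:table}, $54\log(\Pi/27)<246.731$. Therefore
\[C_\infty<-272.25+15.535+246.731+54.704+94.236+20.912=159.868.\qedhere\]
\end{proof}

\end{document}
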